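\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\intr}{\operatorname{int}}

\begin{document}

\title[Stefan-type problems in planar random media]{Homogenization of one-phase Stefan-type problems with a nonlinear free boundary velocity in planar random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-phase Stefan and Hele-Shaw problems in the plane with the free boundary velocity $f(x/\e,Du)$, where $f$ is a stationary ergodic random field that depends nonlinearly on the size and the direction of the gradient. In general such problems have no obstacle formulation. We prove that the solutions converge almost surely to the solution of a problem with a deterministic continuous velocity, and that the free boundaries converge with respect to the Hausdorff distance. No mixing or isotropy of the medium, no convexity or homogeneity of the velocity, and no geometric condition on the smooth initial domain is assumed.
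\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large-scale motion of a melting front through a random medium in the plane. Let the source $K\subset\R^2$ be the closure of a smooth bounded domain, and let $\sigma\in[0,1]$ and $\e>0$. We look for a function $u^\e\geq0$ that solves
\begin{equation}\label{Stefan}
\left\{
\begin{aligned}
\sigma u_t-\Delta u&=0 &&\text{in }\{u>0\}\setminus K,\\
u&=1 &&\text{on }K,\\
\frac{u_t}{|Du|}&=f\Big(\frac x\e,Du\Big) &&\text{on }\partial\{u>0\},\\
u(\cdot,0)&=u_0 &&\text{in }\R^2.
\end{aligned}
\right.
\end{equation}
For $\sigma>0$ this is a one-phase Stefan-type problem for the temperature of water in contact with ice. For $\sigma=0$ it is a Hele-Shaw-type problem for the pressure of a fluid between two plates, for which two is the physical dimension. The third line prescribes the outward normal velocity of the free boundary. A constant anisotropic diffusion is included by a linear change of variables.

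We fix positive constants $\lambda,\Lambda,L$. A \emph{medium} is a function $f$ on $\R^2\times\R^2$ such that
\begin{equation}\label{media}
\begin{gathered}
\lambda|p|\leq f(x,p)\leq\Lambda|p|,\qquad f(x,p)\leq f(x,sp)\quad\text{for }s\geq1,\\
|f(x,p)-f(y,q)|\leq L\big(|p|\,|x-y|+|p-q|\big).
\end{gathered}
\end{equation}
The set $\F$ of all media is a compact metric space under locally uniform convergence. A \emph{stationary ergodic medium} is a Borel probability measure $\PP$ on $\F$ that is invariant and ergodic under the translations $\tau_yf=f(\cdot+y,\cdot)$. The initial data are assumed to satisfy
\begin{equation}\label{data}
\begin{aligned}
&u_0\in C(\R^2),\quad 0\leq u_0\leq1,\quad u_0=1\text{ on }K,\quad \Delta u_0\geq0\text{ in }\R^2\setminus K,\\
&\Omega_0:=\{u_0>0\}\text{ is bounded and has a $C^2$ boundary}.
\end{aligned}
\end{equation}
If $\sigma=0$, then $u_0$ is harmonic in $\Omega_0\setminus K$. If $\sigma>0$, the condition $\Delta u_0\geq0$ makes the temperature nondecreasing in time.

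The homogenization of \eqref{Stefan} is well understood for the law $f=g(x)|p|$, where $1/g$ is the latent heat. The time integral of $u$ then solves an obstacle problem, and the limit is found by averaging $1/g$. This is the basis of the work of Rodrigues \cite{R} and of Kim and Mellet \cite{KM1,KM2}, and of the large-time results of Po\v z\'ar \cite{P1} and of Po\v z\'ar and Vu \cite{PV1,PV2}. The obstacle formulation is lost as soon as the latent heat depends on the orientation of the interface, or the velocity is nonlinear in $|Du|$.

As Po\v z\'ar and Vu point out in \cite{PV2}, the viscosity solutions of Kim \cite{K1} still make sense for such laws; see also \cite{TZ2}. Kim \cite{K2} and Po\v z\'ar \cite{P2} developed homogenization arguments that use the comparison principle in place of the variational structure, but these arguments depend on periodicity. For random media, Turanova and Zhang \cite{TZ1} treated a problem without an obstacle formulation in one dimension. They name the loss of the compactness given by periodicity as a main reason for this restriction. A general result in higher dimensions is not to be taken for granted, since nonconvex Hamilton--Jacobi equations can fail to homogenize in planar stationary ergodic media \cite{Z,FS}.

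There are two difficulties. The first is to relate different scales when no subadditive quantity is known. We consider the set of all gradients and velocities that occur in large-scale limits. At an exposed point of this set, we show that the free boundary is flat down to the microscopic scale around most points. The tool is a Lipschitz envelope of the free boundary, which satisfies a linearized inequality outside a set of small measure. The special role of extreme points is known from Hamilton--Jacobi equations \cite{CS}, and our measure estimate plays the part that the Alexandroff--Bakelman--Pucci estimate has in \cite{CSW}.

The second difficulty is to show that two flat fronts with the same gradient cannot move through the same medium at different speeds. The comparison principle does not apply directly, because the faster front might overtake the slower one from the side. We compare the fronts between two walls that move inward at a high speed. In the plane each wall meets a flat front near a single point, and a rising sun argument selects a first contact for which both of these points are good. The same comparison rules out jumps of the effective velocity as a function of the direction.

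To state the result, we call $T^\e(x)=\inf\{t>0:u^\e(x,t)>0\}$ the arrival time. The notion of solution is given in Section~\ref{sec:notion}, and its existence and uniqueness are proved in Proposition~\ref{wellposed}.

\begin{theorem}\label{main}
Let $\PP$ be a stationary ergodic medium. There exist a continuous function $\bar f$ on $\R^2$, nondecreasing along rays and satisfying $\lambda|p|\leq\bar f(p)\leq\Lambda|p|$, and a set $\F_0\subset\F$ with $\PP(\F_0)=1$, with the following property.

Let $f\in\F_0$ and $\sigma\in[0,1]$, and let $K$ and $u_0$ satisfy \eqref{data}. Let $u^\e$ be the solution of \eqref{Stefan}, and let $u$ be the solution of the same problem with the velocity $\bar f(Du)$. Then, as $\e\to0$:
\begin{enumerate}
\item $T^\e$ converges locally uniformly to the arrival time of $u$, which is continuous;
\item the space-time free boundary $\partial\{u^\e>0\}$ converges to $\partial\{u>0\}$ locally in the Hausdorff distance;
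\item $u^\e\to u$ almost everywhere, and uniformly on every compact set of points of continuity of $u$.
\end{enumerate}
\end{theorem}

In particular, the Stefan and the Hele-Shaw problems have the same effective velocity. The proof gives no rate of convergence. It uses the dimension in an essential way in Section~\ref{sec:comparison}, and we do not know whether the theorem holds in dimensions $n\geq3$. We also do not treat the oscillating diffusion coefficients that are allowed in the variational setting of \cite{KM2,PV2}.

\subsection*{Structure of the paper}
Section~2 contains the basic properties of solutions, estimates for harmonic functions below Lipschitz graphs, and the rescaling. In Section~3 we prove the flatness of the rescaled free boundaries. In Section~4 we compare planar waves. In Section~5 we define $\bar f$ and prove Theorem~\ref{main}.

\subsection*{Notation}
Points of space-time are $Z=(x,t)$, and $E_t$ is the time slice of a set $E$. We write $B_r(x)$ for an open disc, $Q_r=B_r\times(-r,0]$, and $u^*,u_*$ for the semicontinuous envelopes of $u$. For $z=(p,V)$ with $p\neq0$ we set
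\[
\ell_z(x,t)=p\cdot x+|p|Vt,\qquad\text{and, if }V>0,\qquad T_z(x)=-\frac{p\cdot x}{|p|V}.
\]
The \emph{direction} of $z$ is $p/|p|$. The operator $|D|$ has the symbol $|\xi|$ in the variable $x_1$. A statement with $\pm$ stands for two statements.

\section{Preliminaries}

\subsection{Notion of solutions}\label{sec:notion}
Let $m=2L/\lambda>1$. A \emph{law} is a continuous function $f$ such that $f/|p|$ is Lipschitz in $x$ uniformly in $p$, and
\begin{equation}\label{law}
\lambda|p|\leq f(x,p)\leq\Lambda|p|,\qquad f(x,p)\leq f(x,sp)\leq s^mf(x,p)\quad(s\geq1).
\end{equation}
By \eqref{media}, $f(x/\e,p)$ is a law for every $f\in\F$.

We use the viscosity solutions of \cite{K1}, in a form adapted to nondecreasing functions. We keep track of the liquid set $A$ or the ice set $I$ together with the function. A pair $(u,A)$ has an \emph{outer contact} $z$ at $Z_0\in A$ if
\[
u(Z)\leq\ell_z(Z-Z_0)+o(|Z-Z_0|)\qquad\text{for }Z\in A,\ t\leq t_0.
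\]
A pair $(v,I)$ has an \emph{inner contact} $z$ at $Z_0\in I$ if $v(Z)\geq\ell_z(Z-Z_0)-o(|Z-Z_0|)$ for $t\leq t_0$.

\begin{definition}
In an open space-time cylinder, $(u,A)$ is a \emph{subsolution} for $(\sigma,f)$ if:
\begin{enumerate}
\item $u\geq0$ is upper semicontinuous and nondecreasing in $t$, vanishes outside $A$, and satisfies $\sigma u_t\leq\Delta u$ in the viscosity sense;
\item $A$ is closed, and $A_t$ is the closure of $\bigcup_{s<t}A_s$;
\item $V\leq f(x_0,p)$ for every outer contact $(p,V)$ at $(x_0,t_0)$.
\end{enumerate}
A pair $(v,I)$ is a \emph{supersolution} if:
\begin{enumerate}
\item $v$ takes values in $[0,\infty]$, is lower semicontinuous and nondecreasing in $t$, vanishes on $I$, and satisfies $\sigma v_t\geq\Delta v$ outside $I$;
\item $I$ is closed and $I_t$ is nonincreasing;
\item $V\geq f(x_0,p)$ for every inner contact $(p,V)$ at $(x_0,t_0)$.
\end{enumerate}
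For a function $u$ put $A(u)=\overline{\{u>0\}}$ and $I(u)=\{u=0\}$. We call $u$ a \emph{solution} if $(u^*,A(u))$ is a subsolution, $(u,I(u))$ is a supersolution, and $\sigma u_t=\Delta u$ holds classically in $\{u>0\}$ (at each time, if $\sigma=0$).
\end{definition}

The arrival time of a subsolution is $\min\{t:x\in A_t\}$. That of a supersolution or a solution is $\max\{t:x\in I_t\}$.

By monotonicity, a subsolution is subharmonic at each time. In particular it vanishes at the points where $A_t$ has an exterior cone. If a subharmonic function $h\geq0$ vanishes in $B_\rho(x)$ and $\rho\leq r$, then
\begin{equation}\label{annulus}
h(y)\leq\Big(\max_{\overline B_{2r}(x)}h\Big)\log_2\frac{|y-x|}\rho\qquad\text{for }\rho\leq|y-x|\leq2r.
\end{equation}
A subsolution can also be slowed down. By \eqref{law}, for $0<c\leq1$ and $0<\delta<1/2$,
\begin{equation}\label{slow}
c\,u\big(x,(1-2\delta)c^mt\big)\quad\text{is a subsolution for }\big(\sigma,(1-2\delta)f\big).
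\end{equation}

\begin{lemma}[Expansion of the support]\label{expansion}
\textup{(a)} Let $(u,A)$ be a subsolution near $\overline B_{2r}(x)\times[t_1,t_2]$, and let $\rho(t)=\min\{r,\dist(x,A_t)\}$. Then
\[
\rho(t_1)^2-\rho(t_2)^2\leq3\Lambda\int_{t_1}^{t_2}\max_{\overline B_{2r}(x)}u(\cdot,t)\,dt.
\]
\textup{(b)} There is $C_0=C_0(\lambda)$ with the following property. If $u$ is a solution near $\overline B_r(x)\times[t_1,t_2]$ with $\sigma u\leq1$ and $\int_{t_1}^{t_2}u(x,t)\,dt\geq C_0r^2$, then $u(\cdot,t_2)>0$ in $B_r(x)$.
\end{lemma}

\begin{proof}
(a) Suppose not. Then there are a continuous $\mu$, larger than the integrand, and a positive function $b$ with $(b^2)'=-3\Lambda\mu$, $b(t_1)<\rho(t_1)$ and $b(t_2)>\rho(t_2)$. The function $\rho$ is continuous. At the first time when $\rho=b$, \eqref{annulus} gives an outer contact at a nearest point of $A$, with $|p|=\mu/(b\log2)$ and $V=-b'=3\Lambda\mu/(2b)$. This contradicts $V\leq\Lambda|p|$.

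(b) Increasing $t_1$, at a cost of $r^2$ in the integral, we may assume that $u(x,t_1)>0$. Let $\rho(t)=\dist(x,I(u)_t)$. Choose a continuous $\mu\geq0$ that vanishes for $t\leq t_1+3\sigma r^2$, satisfies $\mu(t)\leq u(x,t-\sigma r^2)$ afterwards, and has integral at least $(C_0-5)r^2$. Define $b$ by $0<b(t_1)<\min\{r,\rho(t_1)\}$ and $(b^2)'=c_1\mu$, where $c_1\leq1/4$.

Suppose that $t_0$ is a first time with $\rho(t_0)=b(t_0)\leq r$. Let $t\leq t_0$ be close to $t_0$. Since $\sigma(b^2)'\leq1/4$, the function $u$ is positive on the set
\[
\big\{(y,t-\sigma s):|y-x|^2<b(t)^2-s/4,\ 0\leq s\leq2b(t)^2\big\},
\]
which has a fixed shape after scaling. Harnack's inequality and Hopf's lemma give
\[
u(y,t)\geq c_2\,u(x,t_0-\sigma r^2)\big(1-|y-x|/b(t)\big)
\]
with an absolute constant $c_2$. The resulting inner contact shows that $c_1\geq2\lambda c_2$. For a smaller $c_1$ there is thus no such time, and the claim follows if $c_1(C_0-5)>1$.
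\end{proof}

Part (b) shows that if $u^*(x,t)>0$, then $u$ is positive near $x$, and hence continuous in space there, at all later times. Therefore $u^*(x,t)=u(x,t+)$.

\begin{lemma}[Stability]\label{stability}
Let $\sigma_k\to\sigma$ and $f_k\to f$ locally uniformly. If $(u_k,A_k)$ are locally uniformly bounded subsolutions for $(\sigma_k,f_k)$, then the upper half-relaxed limit of $u_k$, with the set $\limsup A_k$, is a subsolution for $(\sigma,f)$. Likewise, the lower half-relaxed limit of supersolutions $(v_k,I_k)$, with the set $\limsup I_k$, is a supersolution.
\end{lemma}

\begin{proof}
The differential inequalities are stable. Condition (2) for subsolutions follows from Lemma~\ref{expansion}(a). Suppose that the limit has an outer contact $z$ at the origin. Let
\[
\varphi=|x|^2-t+C(1-e^{-\ell_z}),
\]
with $C$ so large that $\Delta\varphi<-1$ in $Q_2$, and fix a small $\delta>0$. After a blow-up, both $\sigma$ and the error in the contact on $Q_2$ are much smaller than $\delta$. Along a subsequence, take $(x_k,t_k)\in A_k$ tending to the origin, and maximize $u_k-\ell_z-\delta\varphi$ over $A_k\cap(\overline B_1\times[-1,t_k])$. The maximum is not attained on the parabolic boundary. Nor is it attained where $u_k>0$, by the differential inequality. Thus $u_k$ has an outer contact within $C\delta$ of $z$, and we pass to the limit. For inner contacts we minimize $v_k-\ell_z+\delta\varphi$.
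\end{proof}

\subsection{The comparison principle}
We need a quantitative form of the usual argument at a first contact. As in \cite{K1,P2}, we enlarge the subsolution by a space-time set. Given a law $f$ and $\delta\in(0,1/2)$, let $r\in(0,1)$ be so small that
\[
(1-2\delta)f(x,p)\leq(1-\delta)f(y,p)\qquad\text{for }|x-y|\leq2r,
\]
and define
\[
\varrho(s)=r\Big(1+\sqrt{\frac s{1+s}}\Big),\qquad\Xi=\{(\xi,s):s\geq0,\ |\xi|\leq\varrho(s)\}.
\]
Note that $\varrho'(0+)=\infty$ and $\varrho'(s)\geq\frac r2(1+s)^{-2}$.

\begin{lemma}\label{touch}
Let $(u,A)$ be a subsolution for $(\sigma,(1-2\delta)f)$ and $(v,I)$ a supersolution for $(\sigma,f)$. Suppose that $Z_0=(x_0,t_0)\in I$ and $Z_0-W\in A$, where $W=(\xi,s)\in\Xi$. Suppose also that $A+\intr\Xi$ does not meet $I$ in $G\times(t_1,t_0)$, where $G\supset\overline B_{6r}(x_0)$ is open. Then
\[
d:=\big(u(\cdot-W)-v\big)_+
\]
satisfies $\sigma d_t\leq\Delta d$ in $G\times(t_1,t_0]$ and is not identically zero there. If $\sigma=0$, then
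\begin{equation}\label{touch est}
(1+s)^{-2}\leq C\max_{\overline B_{6r}(x_0)}d(\cdot,t_0),\qquad C=C(r,\delta,m,\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_0=0$. The sets are separated at time $0$ as well, because $I_t$ decreases and $A+\intr\Xi$ is open. If $s=0$, then $\dist(0,A_0)\leq r$ and $\dist(0,A_{-h})\geq\varrho(h)$ for $h>0$, which contradicts Lemma~\ref{expansion}(a). Hence $s>0$ and $|\xi|=\varrho(s)$.

Let $\tilde u=u(\cdot-W)$. Every point of $I$ in the cylinder lies on the boundary of a disc on which $\tilde u$ vanishes. So $\tilde u=0$ on $I$, and $d$ is a subsolution of the linear equation. For small $t\leq0$, the function $\tilde u(\cdot,t)$ vanishes on $E_t=B_{\varrho(s-t)}(\xi)$, and $I_t$ does not meet $D_t=B_{\varrho(s+t)}(-\xi)$. At $t=0$ these discs are tangent at the origin, where both boundaries move with the speed $V=\varrho'(s)$.

If $\sigma=0$, let $\eta$ be the maximum in \eqref{touch est}. If $\sigma>0$, suppose that $d\equiv0$ and put $\eta=0$. It suffices to prove $\delta V\leq C\eta$.

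Consider the parabolic boundary of $B_h\times(-\sigma h^2,0]$, or the circle $\partial B_h\times\{0\}$ if $\sigma=0$. By \eqref{annulus}, $d\leq C\eta h$ and $\tilde u\leq C'h$ there. By semicontinuity there is a continuous function $g$ on this set with
\[
(\tilde u-C\eta h)_+\leq g\leq\min\{v,C'h\}.
\]
Solve the linear equation in the part of the small cylinder outside $E$ with the data $g+C\eta h$, and in the part inside $D$ with the data $(g-h^2)_+$. In both cases take zero data on the moving circle. We obtain functions $h_1\geq\tilde u$ and $h_2\leq v$. If $\sigma=0$, we do this at each time close to $0$ with the same data; the inequalities persist because $\tilde u$ is nondecreasing and $v$ is lower semicontinuous.

Let $P_i=|Dh_i(0)|$. After parabolic rescaling, both domains converge smoothly to the same half-cylinder (or half-disc) as $h\to0$, and the data stay bounded. Hence $P_1\leq P_2+C\eta+o(1)$. The functions $h_i$ provide an outer and an inner contact $(P_ie,V)$, where $e=-\xi/|\xi|$. (If $P_1=0$ we increase it slightly, and if $P_2=0$ no inner contact is needed.) Since $f$ is monotone and Lipschitz along rays,
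\[
V\leq(1-\delta)f(0,P_1e)\leq(1-\delta)f(0,P_2e)+C\eta+o(1)\leq(1-\delta)V+C\eta+o(1).\qedhere
\]
\end{proof}

A subsolution or supersolution \emph{of \eqref{Stefan}} is one in $(\R^2\setminus K)\times(0,\infty)$ whose values lie between $u_0$ and $1$. We extend it by $1$ to $K$. For a subsolution we also require that each $A_t$ is bounded, and that $A_t\to\overline\Omega_0$ and $u(\cdot,t)\to u_0$ uniformly as $t\to0$. Lemma~\ref{expansion}(a) then gives $A_t\subset\Omega_0+B_{C\sqrt t}$. By the maximum principle, $u(\cdot,t)\to u_0$ at a rate that depends only on $\sigma$, $\Lambda$ and the data. These conditions are therefore stable as well.

\begin{prop}\label{wellposed}
Consider \eqref{Stefan} with an arbitrary law. If $(u,A)$ is a subsolution and $(v,I)$ is a supersolution, then $v>0$ on $\overline\Omega_0\times(0,\infty)$, and
\begin{equation}\label{comparison}
A_s\cap I_t=\emptyset,\qquad u(\cdot,s)\leq v(\cdot,t)\qquad\text{for }0<s<t.
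\end{equation}
There is a unique solution. Its arrival time $T$ is finite and continuous, and its liquid and ice sets are $\{t\geq T(x)\}$ and $\{t\leq T(x)\}$.
\end{prop}

\begin{proof}
At a point of $I_t\cap\partial\Omega_0$, Hopf's lemma in an interior disc would give an inner contact with $V=0$. So $I_t$ does not meet $\overline\Omega_0$, and $v>0$ there by the strong minimum principle.

Slow $u$ down by \eqref{slow} with $c=1-\delta$ and delay it by the time $\delta$. Call the result $(u',A')$. Let $r$ be small, and suppose that $A'+\Xi$ meets $I$. At a first contact we apply Lemma~\ref{touch} with $G=\R^2\setminus(K+\overline B_{3r})$ and $t_1=\delta+s$. The function $d$ has bounded support. It vanishes on the parabolic boundary, because $u_0>1-\delta$ near $K$ and $v(\cdot,\delta)>(1-\delta)u_0$ on $\overline\Omega_0$. Thus $d\equiv0$, a contradiction. Hence $A'\cap I=\emptyset$, and $u'\leq v$ by the maximum principle. Letting $\delta\to0$ gives \eqref{comparison}, and with it the uniqueness.

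For the existence we use Perron's method. The stationary pair $(u_0,\overline\Omega_0)$ is a subsolution, so by Lemma~\ref{stability} there is a maximal subsolution $(u,A)$. Let $v=u_*$, and let $I$ be the closure of the complement of $A$. If $\sigma v_t\geq\Delta v$ failed outside $I$, the usual local bump and its forward translates in time would enlarge $u$. Suppose that $v$ had an inner contact $z$ with $V<f$; we may assume $V>0$. In the notation of Lemma~\ref{stability}, take the function $\ell_z-\delta\varphi+\delta/4$ on $Q_1$ and keep it constant in time for $t\geq0$. Its maximum with $u$ would be a larger subsolution. Thus $(v,I)$ is a supersolution.

By \eqref{comparison}, $A=\{t\geq T\}$ and $I=\{t\leq T\}$ for a continuous $T$ with values in $[0,\infty]$. Moreover $v^*=u$, and $u=v$ almost everywhere, so $v$ solves the equation outside $I$. Every component of $\{T<t\}$ meets $\Omega_0$, since otherwise a minimum of $T$ in it would violate condition (2). Hence $v>0$ outside $I$, and $v$ is a solution. Finally, $T$ is finite by Lemma~\ref{expansion}(b).
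\end{proof}

\subsection{Harmonic functions below a Lipschitz graph}
Let $H:\R\to\R$ be constant outside a bounded interval, with $|H'|\leq\kappa$ and $\kappa$ small. Let $w$ be the harmonic function in $\{x_2<H(x_1)\}$ that vanishes on the graph and for which $w+x_2$ is bounded. We extend it by zero and call it the \emph{potential} of $H$. The function $F=-w_{x_2}-iw_{x_1}$ is the derivative of a conformal map onto the lower half-plane. Set
\[
N(x_1)=\sup_{x_2<H(x_1)}|\log F(x_1,x_2)|.
\]

\begin{lemma}\label{lipschitz}
Let $P$ be the boundary value of $|Dw|$. Then
\begin{equation}\label{calderon}
\|N\|_{L^2}\leq C\|H'\|_{L^2},\qquad\big\|\log P+|D|H\big\|_{L^2}\leq C\kappa\|H'\|_{L^2}.
\end{equation}
If $N(x_1)\leq\delta\leq1/2$, then for all $y$
\begin{equation}\label{cones}
\begin{aligned}
w(y)&\leq(1+2\delta)\big(H(x_1)-y_2+\kappa|y_1-x_1|\big)_+,\\
w(y)&\geq(1-2\delta)\big(H(x_1)-y_2-\kappa|y_1-x_1|\big)_+.
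\end{aligned}
\end{equation}
If $\operatorname{osc}H\leq1$, then $|Dw|\geq c\sqrt w$ on $\{0<w\leq25\}$.
\end{lemma}

\begin{proof}
The function $\log F$ belongs to the Hardy space $H^2$ of the domain, so its nontangential maximal function is bounded in $L^2$ by its boundary values \cite{Ke}. Its imaginary part on the boundary is $-\arctan H'$. By Calder\'on's theorem \cite{C}, the Cauchy singular integral on the graph differs from the one on the line by an operator of norm at most $C\kappa$ in $L^2$. The real part of Plemelj's formula now gives \eqref{calderon}.

On the vertical line through $x_1$, \eqref{cones} follows by integration. It extends to all $y$ because $w$ is nondecreasing in the directions of the cone $\{y_2\leq-\kappa|y_1|\}$.

Finally, $|\arg F|\leq\kappa$. In the half-plane coordinate this gives $|(\log F)'|\leq C\kappa/w$. Since $|F|\geq1/2$ for large $w$, we get $|F|\geq cw^{C\kappa}$ for $w\leq25$.
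\end{proof}

\subsection{Rescaling}
Let $u$ solve \eqref{Stefan}, let $x\in A(u)_t$, and suppose that $B_{4r}(x)$ does not meet $\overline\Omega_0$. By Lemma~\ref{expansion}(a) and the mean value inequality, $\int_0^tu(y,s)\,ds\geq cr^2$ for some $y\in B_{3r}(x)$. By part (b), the restriction of $u$ to the exterior of $\overline\Omega_0$ has the following property, with $c_0=c_0(\lambda,\Lambda)$:
\begin{equation}\label{cork}
\begin{gathered}
\text{if $x\in A(u)_t$ and $B_r(x)$ lies in the spatial domain,}\\
\text{then $u(\cdot,t)>0$ on some disc of radius $c_0r$ in $B_r(x)$.}
\end{gathered}
\end{equation}
A \emph{flow} is a solution in a cylinder that satisfies $\sigma u\leq1$ and \eqref{cork}. The \emph{zoom} of $u$ at $Z_0$ on the scale $\rho$ is $\rho^{-1}u(Z_0+\rho\,\cdot)$. It is again a flow, and it replaces $(\sigma,f,\e)$ by $(\sigma\rho,\tau_{x_0/\e}f,\e/\rho)$.

A sequence $(f_k,\e_k)$ with $f_k\in\F$ and $\e_k\to0$ is \emph{typical} if, for every $\Phi\in C(\F)$, the functions $x\mapsto\Phi(\tau_{x/\e_k}f_k)$ converge weakly-$*$ in $L^\infty(\R^2)$ to $\int\Phi\,d\PP$. By the ergodic theorem there is a set $\F_0$ of full measure such that $(f,\e_k)$ is typical whenever $f\in\F_0$ and $\e_k\to0$.

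A sequence of flows $u_k$ for $(\sigma_k,f_k(\cdot/\e_k,\cdot))$ is \emph{admissible} if $(f_k,\e_k)$ is typical and $\sigma_k\to0$. Typicality amounts to countably many limits, so diagonal arguments apply. In particular it is preserved by zooms at bounded points, on scales that are fixed or tend to zero slowly enough. Around most points it is preserved on all scales.

\begin{lemma}\label{typical}
Let $(f_k,\e_k)$ be typical and $r_k/\e_k\to\infty$. There are sets $G_k\subset B_{10}$ with $|B_{10}\setminus G_k|\to0$ such that the zooms at any points $x_k\in G_k$, on any scales $\rho_k\in[r_k,1]$, form a typical sequence.
\end{lemma}

\begin{proof}
Let $\Phi\in C(\F)$ have mean zero, and let $\Phi_M$ be the average of $\Phi\circ\tau_y$ over $y\in B_M$. Then $|\Phi_M|\in C(\F)$, and its mean tends to zero as $M\to\infty$. Fix $R$. By the maximal inequality, for large $M$ and then large $k$, the averages of $|\Phi_M|(\tau_{\cdot/\e_k}f_k)$ over all discs $B_\rho(x)$ with $\rho\leq R$ are small, except for a small set of $x\in B_{10}$. The averages of $\Phi$ and $\Phi_M$ over a disc of radius $\rho$ differ by $O(M\e_k/\rho)$. A diagonal argument in $\Phi$, $R$ and $M$ concludes the proof.
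\end{proof}

\begin{definition}
We write $z\in\CC^+$ if there is an admissible sequence defined near $\overline Q_1$ with $0\in A(u_k)$ and $u_k^*\leq\ell_z+o(1)$ on $A(u_k)\cap Q_1$. We write $z\in\CC^-$ if there is one with $u_k(0)=0$ and $u_k\geq\ell_z-o(1)$ in $Q_1$.

A pair $z=(p,V)$ with $V>0$ is a \emph{wave} if there is an admissible sequence, on cylinders that exhaust $\R^3$, for which both of these inequalities hold locally uniformly in $\R^3$.
\end{definition}

By diagonal arguments, $\CC^\pm$ are closed in $\{p\neq0\}$, and the set of waves is closed in $\{p\neq0,V>0\}$. Every wave belongs to $\CC^+\cap\CC^-$. The proof of Lemma~\ref{stability} shows that
\begin{equation}\label{bounds}
V\leq\Lambda|p|\ \text{ on }\CC^+,\qquad V\geq\lambda|p|\ \text{ on }\CC^-.
\end{equation}
We say that $z_1=(p_1,V_1)$ \emph{outruns} $z_2=(p_2,V_2)$, and write $z_1\succ z_2$, if
\[
V_1\min\{1,|p_2|/|p_1|\}^m>V_2>0.
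\]
This is an open condition. The main task is to show that no element of $\CC^+$ outruns an element of $\CC^-$ with the same direction.

\section{Flatness of the rescaled free boundaries}

Let $u$ be a flow from the sequence of a wave $z$, with the arrival time $T$. A point $x\in B_1$ is \emph{$(\kappa,r)$-flat} if
\begin{equation}\label{flat T}
|T(y)-T(x)-T_z(y-x)|\leq\kappa|y-x|+r\qquad\text{for }y\in B_2,
\end{equation}
and, with $Z_x=(x,T(x))$ and with the sign under consideration,
\begin{equation}\label{flat u}
\pm\big(u(Z_x+Z)-\ell_z(Z)_+\big)\leq\kappa|Z|+r\qquad\text{for }|Z|\leq1.
\end{equation}
The wave is \emph{$\pm$tame} if its sequence can be chosen so that, for every $\kappa>0$,
\[
\lim_{R\to\infty}\limsup_{k\to\infty}\big|\{x\in B_1:x\text{ is not $(\kappa,R\e_k)$-flat for }u_k\}\big|=0.
\]
Tame waves are our substitute for correctors. This section is devoted to the following result.

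\begin{prop}\label{tame exist}
Let $(p,V)\in\CC^\pm$ with $V>0$. Then there are $\pm$tame waves that converge to a wave $(sp,V')$ with $s>0$, $\pm(1-s)\geq0$ and $\pm(V'-V)\geq0$.
\end{prop}

When we work with a single pair $z$, we rotate the plane and change the units of $u$ and $t$ so that $z=(-e_2,1)$ and $\ell:=\ell_z=t-x_2$. This changes only the constants.

\subsection{Construction of barriers from Lipschitz envelopes}\label{sec:envelope}
Let $u_k$ be the sequence of a normalized wave, and fix a sign. Take small constants $0<\kappa_1\leq\kappa_2$, and numbers $r_k\to0$ with $r_k/\e_k\to\infty$. We omit the index $k$ where possible. For $X=(x_1,t)$ let
\[
\phi(X)=\big(\kappa_1^2x_1^2+\kappa_2^2t^2+r_k^2\big)^{1/2}.
\]
For a point $\hat Y=(y,s)\in[-10,10]^3$ write $Y=(y_1,s)$. For the signs $+$ and $-$ respectively, define
\[
\psi(X)=\max_{\hat Y\in A(u_k)}\big(y_2-s-\phi(X-Y)\big),\qquad
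\psi(X)=\min_{\hat Y\in I(u_k)}\big(y_2-s+\phi(X-Y)\big).
\]
An extremal point $\hat Y$ is called a \emph{tip} of $X$. We put $\hat X=(x_1,t+\psi(X),t)$. Clearly $|\psi_{x_1}|\leq\kappa_1$ and $|\psi_t|\leq\kappa_2$. Moreover $\psi\to0$ and $\hat Y-\hat X\to0$ uniformly on $[-7,7]^2$. The map from $X$ to the spatial part of $\hat X$ is bi-Lipschitz, with a constant close to one.

Let $\chi$ be a cut-off function that equals $1$ on $[-5,5]^2$ and is supported in $(-6,6)^2$. Let $\eta_k\to0$ slowly, and set
\[
H=t+\chi\psi\pm\eta_k(1-\chi).
\]
Let $w(\cdot,t)$ be the potential of $H(\cdot,t)$, and $N(x_1,t)$ its maximal function. By the maximum principle,
\begin{equation}\label{time}
w(x,t+h)\text{ lies between the two values }w\big(x-(1\pm2\kappa_2)he_2,t\big).
\end{equation}

\begin{lemma}\label{barrier}
Let $X\in[-5,5]^2$ have the tip $\hat Y$, and let $u^X=u_k(\cdot+\hat Y-\hat X)$. For large $k$, the following holds in the box $\{|x_1|,|t|\leq7,\ |x_2|\leq8\}$. For the sign $+$, $A(u^X)\subset\{x_2\leq H\}$ and $(u^X)^*\leq w$. For the sign $-$, $u^X\geq(1-C\sigma_k)w$.
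\end{lemma}

\begin{proof}
Consider the sign $+$, and let $\hat Y'=(y',s')\in A(u_k)$. Its translate lies over $X'=Y'+X-Y$ and has
\[
x_2-t=y_2'-s'-\phi(X'-Y')\leq\psi(X').
\]
This proves the inclusion. For the sign $-$, we obtain in the same way that $u^X>0$ in $\{x_2<H\}$.

The function $w-\ell$ is bounded and harmonic, with the boundary values $H-t$. These equal $\pm\eta_k$ where $\chi=0$. Hence $\pm(w-\ell)\geq c\eta_k$ on the part of the parabolic boundary of the box that lies in $\{x_2\leq H\}$. Since $\eta_k\to0$ slowly, $\pm(w-u^X)\geq0$ there. For the sign $+$ we conclude because $(u^X)^*$ is subharmonic.

For the sign $-$, note that $0\leq w_t\leq2|Dw|$ by \eqref{time}. Let $g(0)=0$ and $g'(s)=\exp(C\sigma_k(\sqrt s-5))$. Then $\Delta g(w)=g''(w)|Dw|^2\geq\sigma_kg(w)_t$ by the last claim of Lemma~\ref{lipschitz}. Since $g(w)\leq w$ in the box, we get $u^X\geq g(w)$.
\end{proof}

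For almost every $X$, the gradient and the normal velocity of the barrier are
\[
z_k(X)=\Big(Dw(\hat X),\ H_t(X)\big/\sqrt{1+H_{x_1}(X)^2}\Big).
\]
The tips may all lie in atypical parts of the medium. The next lemma holds because we look at a tip of $X$ only on a scale comparable to its distance from $X$.

\begin{lemma}\label{envelope}
If $\mathcal K\subset\{p\neq0\}$ is compact and disjoint from $\CC^\pm$, then
\[
\big|\{X\in[-4,4]^2:z_k(X)\in\mathcal K\}\big|\to0.
\]
\end{lemma}

\begin{proof}
We take the sign $+$; for the sign $-$, the same argument applies to $-\psi$. We first find many points where the graph has tangent paraboloids on both sides, by the sliding method of \cite{S}.

Fix $s\in(0,1)$. For $X'\in[-4,4]^2$, maximize $\psi(X)-s\phi((X-X')/s)$ over $X\in[-7,7]^2$. Let $E_k$ be the set of all the maximum points. It lies within $o(1)$ of $[-4,4]^2$. At $X\in E_k$, the function $\psi$ is also touched from below by a vertical translate of $-\phi(\cdot-Y)$. Comparing the gradients, we find that $(X-X')/s=Y-X$.

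The second-order Taylor remainder of $\phi$ at a point $W$, for an increment $W'$, lies between $0$ and $|W'|^2/(2\phi(W))$. With $\rho=\phi(Y-X)\geq r_k$, we thus have
\begin{equation}\label{two sided}
|\psi(X+W')-\psi(X)-D\psi(X)\cdot W'|\leq\frac{|W'|^2}{s\rho}.
\end{equation}
So the map $X\mapsto X'=X-s(D\phi)^{-1}(D\psi(X))$ is Lipschitz on $E_k$. Almost everywhere on $E_k$ we have $-D^2\phi\leq D^2\psi\leq s^{-1}D^2\phi$, with $D^2\phi$ evaluated at $Y-X$. The eigenvalues of the differential of the map therefore lie in $[0,1+s]$. By the area formula, $|E_k|\geq64(1+s)^{-2}$.

Suppose that the lemma fails. For small $s$, along a subsequence, we find $X_k\in E_k$ with $z_k(X_k)\to z'\in\mathcal K$ such that the spatial part of $\hat X_k$ lies in the set $G_k$ of Lemma~\ref{typical}. The tip is within $C\rho_k$ of $\hat X_k$, where $C$ depends on $\kappa_1$. Hence the zooms of $u_k$ at the tips on the scales $\rho_k$ are admissible.

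By \eqref{two sided}, the domain of $w$ has interior and exterior tangent discs of radius $cs\rho_k$ at $\hat X_k$. Hopf's lemma and the monotonicity of $w$ give $w\leq C\rho_k|Dw(\hat X_k)|$ on this scale. The pointwise boundary $C^{1,\alpha}$ estimate then shows that zooms of $w$ at $\hat X_k$ on any scales $o(\rho_k)$ converge to $(\ell_{z'})_+$ at time zero. At other times the limit is harmonic in $\{\ell_{z'}>0\}$, vanishes elsewhere, and has the same slope by \eqref{time}. So the limit is $(\ell_{z'})_+$.

We now zoom slowly beyond the scale $\rho_k$ and use Lemma~\ref{barrier}. This gives $z'\in\CC^+$, a contradiction.
\end{proof}

\begin{lemma}\label{criterion}
Suppose that for every $\theta>0$ there are $\kappa_1\leq\kappa_2\leq\theta$ such that, for every choice of $r_k$,
\begin{equation}\label{small slope}
\limsup_{k\to\infty}\int_{[-3,3]^2}\Big(\frac{|\psi_{x_1}|}{\kappa_1}+\frac{|\psi_t|}{\kappa_2}\Big)\,dX\leq\theta.
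\end{equation}
Then the wave is $\pm$tame.
\end{lemma}

\begin{proof}
Otherwise there are $\kappa>0$ and $R_k\to\infty$, with $R_k\e_k\to0$, such that along a subsequence the points that are not $(\kappa,R_k\e_k)$-flat have measure bounded below. Take $r_k=\sqrt{R_k}\,\e_k$.

Let $S(x)$ be the time at which the graph $x_2=t+\psi$ passes through $x$. Then $S-x_2$ is $C\theta$-Lipschitz and $\pm(T-S)\geq-2r_k$. The integrand in \eqref{small slope} is at most $1/2$ outside a set of measure $3\theta$. At such points, $D\psi(X)=\pm D\phi(Y-X)$ forces $\phi(Y-X)\leq2r_k$. Thus $|\hat Y-\hat X|\leq r':=Cr_k/\kappa_1$.

Fix a small $\delta>0$. By the maximal inequality, the following holds for $x\in B_1$ outside a set of measure $C\theta/\delta^2$. For every $y\in B_2$, with $h=\delta|y-x|+r'$, the disc $B_h(y)$ contains the spatial part of such a point $\hat X$. So there is a tip within $Ch$ of $(y,S(y))$. The same is true for every point $y''\in B_{C'h}(y)$ in place of $y$, with the same $h$, if $C'\delta$ is small. We claim that
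\begin{equation}\label{T S}
|T(y)-S(y)|\leq Ch.
\end{equation}

For the sign $+$, let $(y',s')\in A(u_k)$ be this tip. The disc $B_{2h}(y')$ is frozen until the time $s'-Ch$. By Lemma~\ref{expansion}(a), $u_k^*(\cdot,s')\geq ch$ at some point of its closure. By part (b), $T(y)\leq s'+Ch$.

For the sign $-$, apply \eqref{cork} at $(y,T(y))$ with a radius $C'h$. If $C'$ is large, the liquid disc that we obtain contains the spatial part of a tip $(y',s')\in I(u_k)$ with $s'\geq S(y)-Ch$. Hence $T(y)>s'$. This proves \eqref{T S}.

Applying \eqref{T S} to $y$ and to $x$ gives \eqref{flat T} with the error $C(\theta+\delta)|y-x|+Cr'$. By \eqref{calderon}, $N(X)\leq\sqrt{\kappa_1}$ outside a set of measure $C\kappa_1$. At such points, \eqref{cones} and \eqref{time} give $|w(\hat X+Z)-\ell(Z)_+|\leq C\sqrt\theta\,|Z|$. Lemma~\ref{barrier} then gives \eqref{flat u} with the error $C\sqrt\theta\,|Z|+Cr'$. Since $r'=o(R_k\e_k)$, we reach a contradiction by choosing first $\delta$ and then $\theta$ small.
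\end{proof}

\subsection{Exposed points}
A pair $(p,V)\in\CC^\pm$ with $V>0$ is \emph{exposed} if there is a vector $\beta$ with $\beta\cdot p>0$ such that
\begin{equation}\label{exposed}
\pm\big(V'-V-\beta\cdot(p'-p)\big)\leq o(|p'-p|)\qquad\text{for }(p',V')\in\CC^\pm,\ p'\to p.
\end{equation}
After normalization we write $\beta=(b,-a)$, where $a>0$. We linearize the free boundary condition at such a point, in the spirit of \cite{DS}. The first step is a strong maximum principle.

\begin{lemma}\label{is wave}
An exposed point of $\CC^\pm$ is a wave.
\end{lemma}

\begin{proof}
Let $u_k$ be a sequence from the definition of $\CC^\pm$. Let $\hat u$ be the upper (for $+$) or lower (for $-$) half-relaxed limit of any subsequence. Put $t_0=1/(8+8|b|)$ and $U=\{\ell>0\}\cap(B_1\times(-t_0,0))$. The function $\pm(\ell-\hat u)$ is nonnegative in $U$ and superharmonic at each time. We claim that it vanishes.

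Use the coordinates $\xi=x_1+bt$ and $y=\ell$, and the box $\mathcal R=\{|\xi|,|y|\leq1/4,\ -t_0\leq t\leq0\}$. If the claim fails, there is a time interval during which $\pm(\ell-\hat u)\geq c>0$ on the face $y=1/4$. Let $\gamma\geq0$ be smooth, nonzero and supported in this interval. Solve
\[
\alpha'\sinh\tfrac\pi2=2\pi a\big(\gamma-\alpha\cosh\tfrac\pi2\big),\qquad\alpha(-t_0)=0,
\]
so that $\alpha(0)>0$. Define
\[
\zeta=\cos(2\pi\xi)\big[\alpha(t)\sinh2\pi(\tfrac14-y)+\gamma(t)\sinh2\pi y\big]-\eta(2+t-y^2),
\]
with $\eta>0$ so small that $\zeta(0)>0$. Then $\Delta\zeta=2\eta$, and in these coordinates $\zeta_t=a\zeta_y-\eta$ on $\{y=0\}$.

Let $\varphi=\ell\mp\mu\zeta$ with $\mu>0$ small. For the sign $+$ we maximize $u_k^*-\varphi$ over $A(u_k)\cap\mathcal R$, and for the sign $-$ we maximize $\varphi-u_k$ over $\mathcal R$. The maximum is at least $\mu\zeta(0)$. For large $k$ it is not attained on the parabolic boundary. By the sign of $\Delta\zeta$, it is attained at a free boundary point, where $y=O(\mu)$. A slow zoom at these points shows that the limit $(p',V')$ of $(D\varphi,\varphi_t/|D\varphi|)$ belongs to $\CC^\pm$. However,
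\[
\pm\big(V'-1-\beta\cdot(p'+e_2)\big)=-\mu(\zeta_t-a\zeta_y)+O(\mu^2)=\mu\eta+O(\mu^2).
\]
This contradicts \eqref{exposed} and proves the claim.

It follows that every $Z\in U$ is a limit of points $Z_k$ with $u_k(Z_k)\to\ell(Z)$. On compact subsets of $U$ we eventually have $u_k>0$; for the sign $+$ this follows from Lemma~\ref{expansion}(b). Harnack's inequality and the monotonicity in time now give $u_k\to\ell$ locally uniformly in $U$.

We restrict ourselves to a small neighborhood of the point $(0,-t_0/2,-t_0/2)$ of the plane $\{\ell=0\}$. For the sign $+$, both inequalities in the definition of a wave hold there. For the sign $-$, monotonicity in time gives $u_k\to\ell_+$ there. If $A(u_k)$ accumulated at a point with $\ell<0$, then by \eqref{cork} a fixed disc would be liquid, along a subsequence, before the plane reaches it. Then $\ell_+$ would be harmonic in this disc while the plane crosses it, which is false. So both inequalities hold in this case too, and a slow zoom finishes the proof.
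\end{proof}

\begin{lemma}\label{is tame}
An exposed point of $\CC^\pm$ is a $\pm$tame wave.
\end{lemma}

\begin{proof}
Take $\kappa_1=\kappa_2=\kappa$. In this proof, $o(\kappa)$ refers to the limit $k\to\infty$ followed by $\kappa\to0$. The function $h=H-t\mp\eta_k$ is supported in $[-6,6]^2$, tends to zero uniformly, and has $|Dh|\leq2\kappa$. Let
\[
\mathcal L=\partial_t+a|D|-b\,\partial_{x_1}.
\]
Write $z_k(X)=(p',V')$. By \eqref{calderon}, $(z_k-z)/\kappa$ is bounded in measure, and
\[
V'-1-\beta\cdot(p'+e_2)=\mathcal Lh+o(\kappa)\qquad\text{in measure}.
\]
By \eqref{exposed} and Lemma~\ref{envelope}, $(\pm\mathcal Lh)_+=o(\kappa)$ in measure on $[-4,4]^2$. Since $\|\mathcal Lh\|_{L^4}\leq C\kappa$, this also holds in $L^1$.

Let $\chi_0$ be a cut-off function between $[-3,3]^2$ and $[-4,4]^2$. Since $\int\chi_0\mathcal Lh=\int h\mathcal L^*\chi_0\to0$, we get $\chi_0\mathcal Lh=o(\kappa)$ in $L^1$, and by interpolation in $L^2$. The commutator of $\mathcal L$ and $\chi_0$ is bounded on $L^2$, so $\|\mathcal L(\chi_0h)\|_{L^2}=o(\kappa)$. The symbol of $\mathcal L$ satisfies
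\[
\big|a|\xi|+i(\omega-b\xi)\big|\geq c(|\xi|+|\omega|).
\]
Hence $\|D(\chi_0h)\|_{L^2}=o(\kappa)$, where $D$ is the gradient in $(x_1,t)$. Lemma~\ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tame exist}]
For small $\delta>0$ let
\[
G(p')=\delta|p'|\pm\frac1\delta\bigg[\big(\pm(|p'|-|p|)\big)_+^2+\Big|\frac{p'}{|p'|}-\frac p{|p|}\Big|^2\bigg].
\]
By \eqref{bounds}, the function $\pm(V'-G(p'))$ attains its maximum over $\CC^\pm$. The maximum points stay in a compact subset of $\{p'\neq0,V'>0\}$ as $\delta\to0$. They are exposed, since the radial derivative of $G$ is at least $\delta$. By Lemma~\ref{is tame} they are tame waves. Comparison with the value at $(p,V)$ shows that any limit point has the required form.
\end{proof}

\section{Comparison of planar waves}\label{sec:comparison}

The goal of this section is the following theorem.

\begin{theorem}\label{no gap}
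If $z^+\in\CC^+$ and $z^-\in\CC^-$ have the same direction, then $z^+$ does not outrun $z^-$.
\end{theorem}

\subsection{A local comparison principle}
The next lemma is deterministic and is stated on the microscopic scale. Only one of the two fronts has to be flat down to a fixed scale.

\begin{lemma}\label{local}
Let $z_i=(-q_ie_2,V_i)$, where $0<q_1<q_2$ and $V_1>V_2>0$, and let $\delta\in(0,1/2)$. There is $\kappa>0$ such that the following is impossible for every $R_0\geq1$.

For a sequence $R\to\infty$ there are media $f\in\F$, subsolutions $(u,A)$ for $(0,(1-2\delta)f)$, and supersolutions $(v,I)$ for $(0,f)$. They are defined near $[-5R,5R]^2\times[-6R/V_2,6R/V_2]$, have the arrival times $T_1$ and $T_2$, and satisfy:
\begin{enumerate}
\item $u\leq(\ell_{z_1})_++o(R)$, $v\geq\ell_{z_2}-o(R)$, and $T_i=x_2/V_i+o(R)$ for $i=1,2$;
\item if $v(x,t)\geq\mu>0$, then $B_\rho(x)$ does not meet $I$ at the time $t+2C_0\rho^2/\mu$, provided that this disc and time lie in the domain;
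\item for one fixed $i$, all points $x$ of the square outside a set of area $\kappa R^2$ satisfy
\begin{equation}\label{micro flat}
|T_i(y)-T_i(x)-(y_2-x_2)/V_i|\leq\kappa|y-x|+R_0\qquad\text{for all }y.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there is such a sequence, and put $\theta=\sqrt\kappa$. In Steps 1--3 the constants do not depend on $\kappa$, $R_0$ or $R$.

\smallskip
\textit{\textbf{Step 1.} Regular points.} Define
\[
H_1(x_1,t)=\max_{y\in A_t}\big(y_2-\theta|y_1-x_1|\big),\qquad H_2(x_1,t)=\min_{y\in I_t}\big(y_2+\theta|y_1-x_1|\big).
\]
We use these functions for $|V_it|\leq2R$, and again call the extremal points tips. Let $\eta\to0$ slowly, and let $b(x_1)=\min\{\eta R,\theta(|x_1|-\frac72R)\}$. Let $w_1$ and $w_2$ be the potentials of the $\theta$-Lipschitz functions $\max\{H_1,V_1t+b\}$ and $\min\{H_2,V_2t-b\}$. These functions equal $H_1$ and $H_2$ for $|x_1|\leq3R$. As in Lemma~\ref{barrier}, $u\leq q_1w_1$ and $v\geq q_2w_2$ in the square.

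Fix $q_1<q_1'<q_2'<q_2$. We call $(x_1,t)$ \emph{regular} for $u$, respectively for $v$, if for all $y$
\begin{equation}\label{regular}
\begin{aligned}
u(y,t)&\leq q_1'\big(H_1(x_1,t)-y_2+\theta|y_1-x_1|\big)_+,\\
v(y,t)&\geq q_2'\big(H_2(x_1,t)-y_2-\theta|y_1-x_1|\big)_+.
\end{aligned}
\end{equation}
By Lemma~\ref{lipschitz}, at each time the points $x_1\in[-3R,3R]$ that are not regular have measure at most $C\kappa R$.

Let $(x_1,t)$ be regular for $u$, with the tip $y$. Then $u(\cdot,t)\leq C\rho$ in $B_{2\rho}(y)$, and Lemma~\ref{expansion}(a) gives
\begin{equation}\label{not fast}
\dist(y,A_{t-h})\leq Ch,\qquad H_1(x_1,t)-H_1(x_1,t-h)\leq Ch\qquad(h>0).
\end{equation}
If $(x_1,t)$ is regular for $v$, then $v(\cdot,t)\geq q_2'\rho$ on the cone in \eqref{regular} lowered by $\rho$. Property (2) gives
\begin{equation}\label{not slow}
H_2(x_1,t+h)-H_2(x_1,t)\geq ch\qquad(h>0).
\end{equation}
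When $h$ is comparable to $R$, both estimates follow directly from (1).

Let $\mathcal G$ be the set of the points $(x_1,H_1(x_1,t))$ with $(x_1,t)$ regular for $u$. The function $H_1(x_1,\cdot)$ is continuous and nondecreasing. Cover the times that are not regular by an open set, and apply \eqref{not fast} at the right endpoints of its components. This shows that $\mathcal G$ covers $[-2R,2R]\times[-R,\frac32R]$ up to an area $C\kappa R^2$.

\smallskip
\textit{\textbf{Step 2.} Choice of the walls.} With the set $\Xi$ of Lemma~\ref{touch}, define
\[
\vartheta(a,t)=\min\big\{s:(A+\Xi)_s\cap I_t\cap\{|x_1|\leq a\}\neq\emptyset\big\},\qquad R\leq a\leq3R.
\]
This function is lower semicontinuous, nondecreasing in $t$ and nonincreasing in $a$. It equals $V_2t/V_1+o(R)$. Let $\nu\to\infty$ so slowly that all the errors are $o(R/\nu)$.

Along a segment $a=3R-\nu(t-t_0)$, $0\leq t-t_0\leq2R/\nu$, consider $g=t-\vartheta$. A point of the second half of the segment is a \emph{record} if $g$ is strictly larger there than at all earlier points. The function $g$ is upper semicontinuous, and $g(t)-g(t')\leq t-t'$ for $t'<t$. Hence every value between the maximum over the first half and the final value is taken at a record, and $g$ is $1$-Lipschitz on the records. The record times therefore have measure at least $(1-V_2/V_1-o(1))R/\nu$. Integrating in $t_0$, we see that the records have area at least $cR^2$ in $[R,2R]\times[0,R/V_2]$.

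Let $L_0=C_1R_0$, with a large constant $C_1$. For a record $(a,t)$ put
\[
P^\pm=\big(\pm a,H_2(\pm a,t-1)\big).
\]
We ask, for both signs, that $(\pm a,t-1)$ is regular for $v$, that $P^\pm$ satisfies \eqref{micro flat}, and that $P^\pm+L_0e_2\in\mathcal G$. By \eqref{not slow}, the regular times at which $H_2(x_1,\cdot)$ lies in a set $E$ have measure at most $C|E|$. So our requirements exclude only an area $C\kappa R^2$. If $\kappa$ is small, we can fix a record that meets all of them.

The law does not depend on time. We may thus shift $u$ and $v$ separately in time so that $t=\vartheta(a,t)=0$. Then
\begin{equation}\label{separated}
(A+\Xi)\cap I\cap\{t<0,\ |x_1|\leq a+\nu|t|\}=\emptyset.
\end{equation}
For $t\geq-R/\nu$ this is the record property. For earlier times it follows from (1) and $V_1>V_2$. In addition there is a contact: a point $Z_0=(x^0,0)\in I$ with $|x^0_1|\leq a$, and $W=(\xi,s)\in\Xi$ with $Z_0-W\in A$.

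\smallskip
\textit{\textbf{Step 3.} Estimates at the walls.} Take either of the points $P^\pm$ as the spatial origin. By \eqref{separated},
\begin{equation}\label{order}
T_1(y)\geq\min\{T_2(y),-|y|/\nu\}\qquad\text{for all }y.
\end{equation}
The origin has a tip $y^*\in I_{-1}$, with $y_2^*=-\theta|y_1^*|$. Both arrival times at $y^*$ are at least $-1-|y^*|/\nu$. Since $\theta\gg\kappa+1/\nu$, \eqref{micro flat} gives $T_i(0)\geq-2R_0$. Using \eqref{micro flat} again, we obtain
\begin{equation}\label{late}
T_i>0\qquad\text{on the cone }\{2y_2\geq L_0+\theta|y_1|\}.
\end{equation}
Together with \eqref{order} we also get $T_1(y)\geq-C(R_0+|y|)$. This bounds the time lag of the contact:
\begin{equation}\label{lag}
s\leq C(R_0+|x^0|).
\end{equation}

By the choice of the record, there is a time $t'$, regular for $u$, with $H_1(0,t')=L_0$. We claim that $t'\geq1$. Otherwise let $y\in A_{t'}$ be a tip, so that $y_2=L_0+\theta|y_1|$. Apply \eqref{not fast} with $h=2+2|y|/\nu$. We find a point $y'$ in the cone of \eqref{late} with $T_1(y')<-|y'|/\nu$. By \eqref{order}, both arrival times at $y'$ are negative. This contradicts \eqref{late}.

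By \eqref{regular} and the monotonicity in time, we conclude that
\begin{equation}\label{wall}
\begin{aligned}
u(y,t)&\leq q_1'\big(L_0-y_2+\theta|y_1|\big)_+&&\text{for }t\leq1,\\
v(y,t)&\geq q_2'\big(-y_2-\theta|y_1|\big)_+&&\text{for }t\geq-1.
\end{aligned}
\end{equation}
Let $d=(u(\cdot-W)-v)_+$, taken at time zero. Since $q_1'<q_2'$,
\begin{equation}\label{wedge}
d(y)\leq C(L_0+\theta|y_1|),\qquad d(y)=0\quad\text{if }|y_2|\geq C(L_0+\theta|y_1|).
\end{equation}
The point $x^0$ also lies in this double wedge, since $x^0\in I_{-1}$ and $x^0-\xi\in A_{t'}$. We take $\kappa$ so small that $C\theta\leq1/4$.

\smallskip
\textit{\textbf{Step 4.} The contact is close to a wall.} From now on the constants may depend on $\kappa$ and $R_0$. Let $\rho=a-|x_1^0|$, in the original coordinates, and suppose that $\rho>7$. By Lemma~\ref{touch}, $d$ is subharmonic between the walls $x_1=\pm a$.

In coordinates centered at $P^+$, consider the harmonic function
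\[
\operatorname{Re}\,(L_0/\theta-y_1-iy_2)^{-3}.
\]
On the part of the wedge \eqref{wedge} where $y_1\leq0$, it is positive and comparable to $(1+|y_1|)^{-3}$. Add the symmetric function for $P^-$, and apply the maximum principle on the intersection of the two wedges. This gives $d\leq C\rho^{-3}$ on $\overline B_{6r}(x^0)$. On the other hand, \eqref{touch est} and \eqref{lag} show that the maximum of $d$ on this disc is at least $c\rho^{-2}$. Therefore $\rho\leq C$.

\smallskip
\textit{\textbf{Step 5.} Passage to the limit.} Take the point $P^\pm$ that is nearer to $x^0$ as the origin, and let $R\to\infty$. By Step 4 and \eqref{lag}, $Z_0$ and $W$ stay bounded. Along a subsequence they converge, and so do the media and the closed sets $A$ and $I$. Lemma~\ref{stability} gives a subsolution and a supersolution in $\R^2\times(-\infty,1)$ that satisfy \eqref{wall} and have a contact at time zero.

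Since $\nu\to\infty$, \eqref{separated} shows that in the limit $A+\intr\Xi$ does not meet $I$ at any negative time. By Lemma~\ref{touch}, the corresponding function $d$ at time zero is subharmonic in $\R^2$ and not identically zero. It satisfies \eqref{wedge}. For large $C$, the harmonic function $y_1^2-y_2^2+C$ is positive on the wedge and grows quadratically there. So $d$ is bounded there by every positive multiple of it. Hence $d\equiv0$, a contradiction.
\end{proof}

\begin{prop}\label{tame comparison}
Let $z_j^+$ be $+$tame waves and $z_j^-$ be $-$tame waves. Suppose that they converge to waves $z^+$ and $z^-$ with the same direction, and that one of the two sequences is constant. Then $z^+$ does not outrun $z^-$.
\end{prop}

\begin{proof}
Suppose that $z^+\succ z^-$, and rotate so that the direction is $-e_2$. For suitable $c$ and $\delta$, the change \eqref{slow} turns $z^+$ into a pair $z_1$ that has a smaller slope and a larger speed than $z_2=z^-$. Let $\kappa'$ be a small multiple of the constant $\kappa$ of Lemma~\ref{local}. For the wave of the constant sequence, choose $R_0$ so that the points that are not $(\kappa',R_0\e_k)$-flat have measure much smaller than $\kappa'$ for large $k$.

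Fix $j$, and consider the admissible sequence of $z_j^+$ or $z_j^-$. If $R=R_j\geq j$ is large enough, then for large $k$ at least three quarters of the points $x\in B_1$ are $(1/j,R\e_k/j)$-flat. For the wave of the constant sequence we may also require, by Fubini's theorem, that the points that are not $(\kappa',R_0\e_k)$-flat have density at most $\kappa'$ in $B_{10R\e_k}(x)$.

Let $\mathcal M^\pm\subset\F$ be the closed set of all limit points, as $k\to\infty$, of the media $\tau_{x/\e_k}f_k$ at such points $x$. The distribution of $\tau_{x/\e_k}f_k$, for $x$ uniform in $B_1$, converges weakly to $\PP$. Hence $\PP(\mathcal M^\pm)\geq3/4$, and there is a medium $f\in\mathcal M^+\cap\mathcal M^-$.

Zoom at the corresponding points $Z_x$ on the scale $\e_k$. Pass to subsequences along which the liquid sets, the ice sets and the closures of the sets of flat points converge. Lemma~\ref{stability} gives a subsolution from $z_j^+$ and a supersolution from $z_j^-$, both for $(0,f)$. We slow the subsolution down by \eqref{slow}. As $j\to\infty$, these pairs satisfy (1) of Lemma~\ref{local} by \eqref{flat T} and \eqref{flat u}. They satisfy (2) by Lemma~\ref{expansion}(b). They satisfy (3), with a fixed multiple of $R_0$, by the choice of $x$. This contradicts Lemma~\ref{local}.
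\end{proof}

\subsection{Continuity in the direction}
It remains to exclude a fast and a slow sequence of tame waves whose directions approach each other without ever being equal. We show that the slow directions would force the fast limit to be tame.

\begin{proof}[Proof of Theorem~\ref{no gap}]
Suppose that $z^+\succ z^-$. By Proposition~\ref{tame exist}, we may assume that $z^-$ is a wave and a limit of $-$tame waves $z_j$. Among the elements of $\CC^+$ that have the direction of $z^+$ and no larger slope, take one of the largest speed, and apply the same proposition to it. We may thus also assume that $z^+$ is a wave, normalized as $(-e_2,1)$, and that
\begin{equation}\label{maximal}
(-e_2,V)\notin\CC^+\qquad\text{for }V>1.
\end{equation}
Propositions~\ref{tame exist} and~\ref{tame comparison} show that
\begin{equation}\label{slow directions}
\text{no element of $\CC^+$ with the direction of $z_j$ outruns $z_j$}.
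\end{equation}
For large $j$, the front of $z_j$ is therefore a line of slope $\mu_j\neq0$, and $\mu_j\to0$. After a reflection and a passage to a subsequence, $\mu_j>0$. We will prove that $z^+$ is $+$tame, which contradicts Proposition~\ref{tame comparison}.

We use the envelope of Section~\ref{sec:envelope} with the sign $+$. Fix a small $\kappa_2$. We write $\omega$ for quantities that tend to zero as $k\to\infty$ and then $\kappa_1\to0$.

\smallskip
\textit{\textbf{Step 1.} The time derivative.} By \eqref{calderon}, $N\leq\sqrt{\kappa_1}$ outside a set of measure $\omega$. By Lemma~\ref{envelope}, \eqref{maximal} and the closedness of $\CC^+$, we have $\psi_t\leq\omega$ on $[-4,4]^2$ outside a set of measure $\omega$. Since $\psi\to0$, the integral of $\psi_t$ tends to zero. Hence
\begin{equation}\label{time small}
\int_{[-4,4]^2}|\psi_t|\,dX\leq\omega.
\end{equation}

\smallskip
\textit{\textbf{Step 2.} The space derivative.} Fix $j$ with $\mu:=\mu_j\leq\kappa_1^2$. Outside a set of measure $\omega$, a point $X=(x_1,t)\in[-3,3]^2$ has the following three properties:
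\begin{itemize}
\item $N(X)\leq\sqrt{\kappa_1}$;
\item the spatial part of $\hat X$ lies in the set $G_k$ of Lemma~\ref{typical};
\item the averages of $|\psi_t(x_1,\cdot)|$ over all intervals of length at most $1$ that contain $t$ are at most $\kappa_2/4$.
\end{itemize}
The last one follows from \eqref{time small} and the maximal inequality. We claim that $\psi_{x_1}(X)\leq2\mu$ at these points when $k$ is large.

Suppose not. Let $h$ maximize $y\mapsto\psi(x_1+y,t)-\mu y$ on $[0,1]$. Since $\psi\to0$, we have $h\to0$. Since $D^2\psi\geq-C/r_k$, we have $h\geq cr_k$, with $c$ independent of $k$. Put $X^*=(x_1+h,t)$. On the interval of radius $h$ around $x_1+h$, the graph of $\psi(\cdot,t)$ lies below a line of slope $\mu$ that touches it at $X^*$.

We check that a tip $\hat Y=(y,s)$ of $X^*$ is not far away. Let $\rho=\phi(Y-X^*)$. The tangency gives $\kappa_1^2|y_1-x_1-h|=\mu\rho$, so $\kappa_1|y_1-x_1-h|\leq\rho/4$. If $\rho\geq2r_k$, we use $\hat Y$ as a competitor at the point $(x_1+h,s)$ and get
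\[
\psi(x_1+h,s)-\psi(x_1+h,t)\geq\rho-\big(\rho^2/4+\rho^2/16\big)^{1/2}\geq\tfrac25\rho.
\]
By the third property, the left-hand side is at most $2\kappa_1h+\kappa_2|s-t|/4\leq2\kappa_1h+\rho/4$. In either case $\rho\leq Ch$, with $C$ independent of $k$. So the zooms of $u_k$ at $\hat Y$ on the scale $h$ are admissible.

Take $\hat X^*$ as the origin, and let
\[
\ell'=\mu x_1-x_2+(1-\kappa_2)t.
\]
In $B_h\times[-\sqrt{\kappa_1}\,h,0]$ we have $\{x_2\leq H\}\subset\{\ell'\geq0\}$, because $H_t\geq1-\kappa_2$. By \eqref{cones}, $w\leq\ell'_++C_2\sqrt{\kappa_1}\,h$ there, with an absolute constant $C_2$. The maximum principle on the set $B_h\cap\{\ell'>0\}$ improves this to $w\leq(1+C_3\sqrt{\kappa_1})\ell'_+$ in $B_{h/2}$, where $C_3$ is also absolute.

By Lemma~\ref{barrier}, the pair $z'$ with $\ell_{z'}=(1+C_3\sqrt{\kappa_1})\ell'$ belongs to $\CC^+$. It has the direction of $z_j$ and lies within $O(\kappa_2+\sqrt{\kappa_1})$ of $z^+$. For small $\kappa_2$ and $\kappa_1$ it outruns $z_j$. This contradicts \eqref{slow directions} and proves the claim.

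\smallskip
The integral of $\psi_{x_1}$ also tends to zero, so the claim gives
\[
\int_{[-3,3]^2}|\psi_{x_1}|\,dX\leq C\mu+\kappa_1\omega=\kappa_1\omega.
\]
Together with \eqref{time small}, this is the hypothesis of Lemma~\ref{criterion}. Thus $z^+$ is $+$tame, and the proof is complete.
\end{proof}

\section{Uniform convergence of the solutions and free boundaries}

\subsection{The homogenized velocity}

\begin{lemma}\label{effective}
There is a law $\bar f=\bar f(p)$ such that $V\leq\bar f(p)$ on $\CC^+$ and $V\geq\bar f(p)$ on $\CC^-$.
\end{lemma}

\begin{proof}
For $p\neq0$ define
\begin{align*}
F^+(p)&=\max\Big\{\lambda|p|,\ \sup\big\{V\min(1,s^{-m}):s>0,\ (sp,V)\in\CC^+\big\}\Big\},\\
F^-(p)&=\min\Big\{\Lambda|p|,\ \inf\big\{V\max(1,s^{-m}):s>0,\ (sp,V)\in\CC^-\big\}\Big\}.
\end{align*}
By \eqref{bounds} and $m>1$, only a compact range of $s$ matters. So $F^+$ is upper semicontinuous and $F^-$ is lower semicontinuous. Since
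\[
\min(1,1/s_1)\min(1,s_2)\leq\min(1,s_2/s_1),
\]
Theorem~\ref{no gap} and \eqref{bounds} give $F^+\leq F^-$. Choose a continuous $g$ with $F^+\leq g\leq F^-$, and set
\[
\bar f(p)=\sup_{s>0}g(sp)\min(1,s^{-m}),\qquad\bar f(0)=0.
\]
This function is continuous and satisfies \eqref{law}. It lies between $F^+$ and $F^-$, because $F^-(sp)\min(1,s^{-m})\leq F^-(p)$.
\end{proof}

\subsection*{Proof of Theorem~\ref{main}}
The function $\bar f$ and the set $\F_0$ were defined without reference to $\sigma$, $K$ or $u_0$. Let $f\in\F_0$ and $\e_k\to0$. Let $\overline u$ and $\underline u$ be the half-relaxed limits of $u^{\e_k}$, and let
\[
\overline A=\limsup A(u^{\e_k}),\qquad\underline I=\limsup I(u^{\e_k}).
\]
By Lemma~\ref{stability}, $(\overline u,\overline A)$ is a subsolution of \eqref{Stefan} for the law $\Lambda|p|$, and $(\underline u,\underline I)$ is a supersolution for the law $\lambda|p|$.

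Suppose that $(\overline u,\overline A)$ has an outer contact $z$ at $Z_0$. Then $\overline u(Z_0)=0$, so $x_0\notin\overline\Omega_0$ by Proposition~\ref{wellposed}. Along a subsequence, choose $Z_k\in A(u^{\e_k})$ with $Z_k\to Z_0$. Zoom at $Z_k$ on scales $\rho_k\to0$ that decrease slowly enough. The zooms are flows, their media are typical, and $\sigma\rho_k\to0$. They show that $z\in\CC^+$. In the same way, every inner contact of $(\underline u,\underline I)$ belongs to $\CC^-$. By Lemma~\ref{effective}, the two pairs are a subsolution and a supersolution for the law $\bar f$.

Let $u$ be the solution for this law, and $T$ its arrival time. By \eqref{comparison},
\[
\overline A\subset\{t\geq T(x)\},\qquad\underline I\subset\{t\leq T(x)\},\qquad u\leq\underline u\leq\overline u\leq u^*.
\]
The two inclusions give the locally uniform convergence $T^{\e_k}\to T$. The free boundary of $u^{\e_k}$ is $A(u^{\e_k})\cap I(u^{\e_k})$, and it contains the graph of $T^{\e_k}$ over the exterior of $\overline\Omega_0$. It therefore converges to the graph of $T$ over the complement of $\Omega_0$, which is the free boundary of $u$. Finally, $u^*(x,t)=u(x,t+)$ equals $u(x,t)$ almost everywhere, so the inequalities give the convergence of the solutions. Since the sequence $\e_k$ was arbitrary, the theorem is proved.\qed

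\end{document}
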